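\documentclass[12pt]{amsart}

\title{Large systoles and kissing numbers in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amsfonts,amssymb,amsthm,hyperref}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\kiss}{Kiss}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
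\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\arccosh}{arccosh}

\begin{document}

\begin{abstract}
We construct closed hyperbolic $n$-manifolds of arbitrarily large volume with more than $\vol^{1+\eps}$ shortest closed geodesics, where $\eps>0$ does not depend on $n$. This answers a question of D\'oria, Freire and Murillo. We also construct closed hyperbolic $n$-manifolds with systole at least $\frac{1-o(1)}{n-1}\log\vol$, which is optimal up to a factor of $2$. The best previous constant was $\frac{8}{n(n+1)}$. The proofs use random covers and reflections along totally geodesic hypersurfaces.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{systole} $\sys(M)$ of a closed hyperbolic $n$-manifold $M$ is the least length of a closed geodesic in $M$, and its \emph{kissing number} $\kiss(M)$ is the number of oriented closed geodesics of that length. Extending a theorem of Parlier \cite{Par}, Fortier Bourque and Petri \cite{FBP} proved that
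\begin{equation}\label{eq:FBP}
\kiss(M)\leq A_n\vol(M)\,\frac{e^{(n-1)\sys(M)/2}}{\sys(M)}.
\end{equation}
Since open balls of radius $\sys(M)/2$ are embedded, we also have
\begin{equation}\label{eq:ball}
\sys(M)\leq\frac{2}{n-1}\log\vol(M)+O_n(1).
\end{equation}
Together, these bounds lead to $\kiss(M)=O_n(\vol(M)^2/\log\vol(M))$ for large volume, with an exponent that is the same in all dimensions. How far these bounds are from the truth is one of the basic extremal problems in hyperbolic geometry (see \cite{PetriNotes,MurilloSurvey}).

\subsection*{Low dimensions}
In dimensions $2$ and $3$, congruence covers of arithmetic manifolds come fairly close. Their systoles reach two thirds of the bound \eqref{eq:ball} \cite{BS,KSV}, and their kissing numbers reach $\vol^{4/3-o(1)}$ \cite{Schmutz,DFM}.

\subsection*{High dimensions}
The known examples deteriorate as $n$ grows. Murillo \cite{Murillo} showed that principal congruence covers give systoles of size $\frac{8}{n(n+1)}\log\vol$, and with D\'oria that this constant is sharp for such covers. D\'oria, Freire and Murillo \cite[Theorem B]{DFM} found, for every $n\geq2$, closed hyperbolic $n$-manifolds of arbitrarily large volume with
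\begin{equation}\label{eq:DFM}
\kiss(M)\geq c_n\,\frac{\vol(M)^{1+\frac{1}{3n(n+1)}}}{\log\vol(M)}.
\end{equation}
To our knowledge, these are the best lower bounds to date for $n\geq 4$. The same authors asked whether the exponent in \eqref{eq:DFM} can be replaced by $1+\eps$ with $\eps>0$ independent of $n$ \cite[Question 2]{DFM}. Our first result shows that it can.

\begin{thm}\label{thm:kiss}
For every $n\geq5$, there exist a constant $a_n>0$ and closed hyperbolic $n$-manifolds $M_j$ with $\sys(M_j)\to\infty$ such that
\[
\kiss(M_j)\geq a_n\vol(M_j)\,\frac{e^{(n-4)\sys(M_j)/8}}{\sys(M_j)}
\qquad\text{and}\qquad
\kiss(M_j)\geq\vol(M_j)^{1+\frac{n-4}{10n-8}-o(1)}.
\]
\end{thm}

The last exponent increases with $n$, from $43/42$ towards $11/10$. Using \eqref{eq:DFM} for $n\leq4$, we get a statement that is uniform in the dimension.

\begin{cor}
For every $n\geq2$, there exist closed hyperbolic $n$-manifolds $M$ of arbitrarily large volume with $\kiss(M)\geq\vol(M)^{1+1/61}$.
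\end{cor}

\subsection*{Large systoles}
As pointed out in \cite{DFM}, inequality \eqref{eq:FBP} forces such manifolds to have systole at least of order $\frac1n\log\vol$, whereas only the order $\frac1{n^2}\log\vol$ was known to occur. Our second result closes this gap, and is the main ingredient in the proof of the first.

\begin{thm}\label{thm:sys}
Let $M$ be a closed arithmetic hyperbolic manifold of simplest type and of dimension $n\geq2$, and let $\eps>0$. For every large enough $L$, there exists a cover $M_L\to M$ such that
\[
\sys(M_L)>L\qquad\text{and}\qquad\vol(M_L)\leq e^{(n-1+\eps)L}.
\]
\end{thm}

Manifolds of simplest type exist in every dimension. In view of \eqref{eq:ball}, the theorem therefore determines the largest possible systole up to a factor of $2$.

\begin{cor}
Let $n\geq 2$ and let $S_n(v)$ be the supremum of the systoles of closed hyperbolic $n$-manifolds of volume at most $v$. Then
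\[
\frac1{n-1}\leq\liminf_{v\to\infty}\frac{S_n(v)}{\log v}\leq\limsup_{v\to\infty}\frac{S_n(v)}{\log v}\leq\frac2{n-1}.
\]
\end{cor}

The lower bound exceeds Murillo's constant for every $n\geq6$, by a factor asymptotic to $n/8$. It is the analogue of the Erd\H{o}s--Sachs bound for the girth of regular graphs \cite{ES}. For surfaces, this bound was reached by combinatorial methods in \cite{PW,Cai}. We do not determine the optimal constant for the systole or the optimal exponent for the kissing number.

\subsection*{Comments on the proofs}
An embedded totally geodesic hypersurface with many components gives a homomorphism from the fundamental group to a free group, as in the work of Millson \cite{Millson} and Lubotzky \cite{Lubotzky}. We compose it with a random homomorphism to $\SL_2(\FF_p)$. Random homomorphisms of this kind were used to get graphs of large girth in \cite{GHSSV} and surfaces of large systole in \cite{LP}. One hypersurface cannot detect all closed geodesics, so we use finitely many Hecke translates of it, chosen so that \emph{every} geodesic crosses most of them. A direct union bound would then lose a factor of $3$. We recover it by showing that a geodesic is unusually likely to survive in the cover only if it nearly retraces itself, up to certain elements of the commensurator, and that such geodesics are rare.

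For Theorem \ref{thm:kiss}, the shortest geodesics are doubles of the common perpendiculars between mirrors of a reflection group. Such doubles were used in \cite{Agol,BT} to make the systole small. The fact that many of them have exactly the minimal length comes from a congruence modulo the square of the level, as in \cite{BS,Schmutz,Murillo,DFM}. Imposing a congruence of level $q$ through a principal congruence subgroup costs an index of about $q^{n^2/2}$. We instead let each reflection act on a finite affine space as a \emph{point} reflection, which costs only $q^{O(n)}$. The remaining short geodesics are removed using Theorem \ref{thm:sys}.

\section{Arithmetic manifolds}

Throughout the paper, $m:=n+1$. Let $K\subset\RR$ be a totally real number field of degree $d$ with ring of integers $\calO$. Let $f$ be a diagonal quadratic form in $m$ variables with coefficients in $\calO$. We assume that $f$ has signature $(n,1)$, that its other Galois conjugates are definite, and that it has no non-trivial zero in $K^m$. We write $\langle\cdot,\cdot\rangle$ for the bilinear form with $\langle x,x\rangle=f(x)$.

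We identify $\HH^n$ with one sheet of $\{f=-1\}$, or with the set of negative lines, so that the orthogonal group of $f$ acts on it. Let $G$ be the identity component of this group, and let $G_K$ and $G_\calO$ consist of its elements with entries in $K$ and $\calO$. Then $G_\calO$ is a cocompact lattice in $G$, and $G_K$ is dense in $G$ and commensurates $G_\calO$ (see \cite[Chapters 5 and 6]{Morris}). A closed hyperbolic manifold is \emph{arithmetic of simplest type} if its fundamental group is, up to conjugation, commensurable with such a group $G_\calO$. For a positive integer $Q$, the kernel $G_\calO(Q)$ of reduction modulo $Q$ has index at most $Q^{dm^2}$ in $G_\calO$.

A vector $w$ with $f(w)=c>0$ defines a cooriented hyperplane $w^\perp\subset\HH^n$. If $f(w')=c$ as well, then
\[
\cosh\dist(w^\perp,w'^\perp)=\max\left(1,|\langle w,w'\rangle|/c\right),
\]
and the other conjugates of $\langle w,w'\rangle$ are bounded in terms of $c$ by the Cauchy--Schwarz inequality when $w,w'\in K^m$.

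We will repeatedly use the following consequence of the integrality of norms. If $\xi\in Q\calO$ is non-zero and its other conjugates have absolute value at most $C$, then
\begin{equation}\label{eq:norm}
|\xi|\geq Q/C^{d-1}.
\end{equation}

\begin{lem}\label{lem:collar}
Fix $c\in\calO$ with $c>0$. If $w,w'\in\calO^m$ are distinct, congruent modulo $Q$, and satisfy $f(w)=f(w')=c$, then $\dist(w^\perp,w'^\perp)\geq\log Q-O(1)$.
\end{lem}
\begin{proof}
Apply \eqref{eq:norm} to $c-\langle w,w'\rangle=\langle w,w-w'\rangle=f(w-w')/2\neq0$.
\end{proof}

We also need to allow bounded denominators. For positive integers $Q$ and $D$, let $\Lambda(Q,D)$ be the set of matrices $g$ that preserve $f$ and satisfy $g-1\in\frac QD\Mat_m(\calO)$. This set contains $G_\calO(Q)$.

\begin{lem}\label{lem:displacement}
Fix $D\geq1$. There is a $D'$ such that $\Lambda(Q,D)^{-1}\Lambda(Q,D)\subset\Lambda(Q,D')$ for all $Q$. Moreover, $\dist(x,gx)\geq\log Q-O(1)$ for all $g\in\Lambda(Q,D)\setminus\{1\}$ and all $x\in\HH^n$.
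\end{lem}
\begin{proof}
If $A$ is the matrix of $f$, then $g^{-1}-1=A^{-1}(g-1)^TA$. Together with the identity $gg'-1=(g-1)+(g'-1)+(g-1)(g'-1)$, this gives the first assertion. For the second, note that $G_\calO$ normalizes $\Lambda(Q,D)$, so we may assume that $x$ lies in a fixed compact set. The entries of $g$ are then $O(e^{\dist(x,gx)})$. Their other conjugates are bounded, since the corresponding orthogonal groups are compact. Now apply \eqref{eq:norm} to a non-zero entry of $D(g-1)$.
\end{proof}

\section{Walls}

Fix $v\in\calO^m$ with $f(v)>0$. By Lemmas \ref{lem:collar} and \ref{lem:displacement}, we can fix a torsion-free congruence subgroup $\Gamma_*\subset G_\calO$ such that distinct vectors in the orbit $\calW:=\Gamma_*v$ define hyperplanes at distance at least $1$ from each other. These hyperplanes are the \emph{walls} of $\calW$, and we use the same term for the translates $g\calW$ with $g\in G_K$.

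\begin{lem}\label{lem:midpoint}
A geodesic segment that meets two hyperplanes at distance $b\geq1$ from each other passes within distance $2$ of the midpoint of their common perpendicular.
\end{lem}
\begin{proof}
In the Klein model centered at the midpoint, the hyperplanes are $\{x_1=\pm\tanh(b/2)\}$. These are disks of Euclidean radius $1/\cosh(b/2)<0.89<\tanh2$. By convexity, the segment meets $\{x_1=0\}$ at a point of Euclidean norm less than $\tanh 2$.
\end{proof}

A geodesic segment \emph{crosses} a hyperplane if its endpoints lie strictly on opposite sides. For $J\geq m$, we call the segment \emph{$J$-rich} for $g\calW$ if it crosses the walls of $J$ vectors in $g\calW$, any $m$ of which are linearly independent.

\begin{prop}\label{prop:colors}
For all $J\geq m$ and $\delta>0$, there exist $\rho>0$ and $g_1,\dots,g_k\in G_K$ with the following property. Every geodesic segment of length $\rho$ in $\HH^n$ is $J$-rich for $g_a\calW$ for all but at most $\delta k$ indices $a$.
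\end{prop}

The $g_a$ need not be distinct. The proof uses a weak form of the equidistribution of Hecke points (compare \cite{COU}), which we prove directly.

\begin{lem}\label{lem:hecke}
Let $\psi_0:\Gamma_*\backslash G\to\RR$ be continuous. Its mean value is a uniform limit of functions of the form $x\mapsto\frac1k\sum_{a=1}^k\psi_0(g_a^{-1}x)$ with $g_a\in G_K$.
\end{lem}
\begin{proof}
A continuous function on $G$ that is invariant under a finite-index subgroup of $\Gamma_*$ has a well-defined mean value, which is unchanged under left translation by $G_K$. Let $\calA$ be the uniform closure of the set of $\Gamma_*$-invariant functions of the form in the statement. All functions in $\calA$ have the same mean as $\psi_0$. They are uniformly bounded and equicontinuous for a left-invariant metric, so $\calA$ is compact. Choose $\psi\in\calA$ minimizing the mean of $\psi^2$.

Let $g\in G_K$ and let $\gamma_1,\dots,\gamma_l$ represent $\Gamma_*/(\Gamma_*\cap g\Gamma_*g^{-1})$, with $\gamma_1=1$. The average of the $l+1$ functions $\psi(x)$ and $\psi(g^{-1}\gamma_i^{-1}x)$ belongs to $\calA$, and each of them has the same mean square as $\psi$. By minimality and strict convexity, they are all equal. So $\psi$ is invariant under the dense subgroup $G_K$, hence constant.
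\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:colors}]
We first find one $J$-rich segment for $\calW$. Fix $x\in\HH^n$. Suppose we have $w_1,\dots,w_j\in\calW$, any $m$ or fewer of which are independent, and a non-empty open set $U\subset\partial\HH^n$ separated from $x$ by each $w_i^\perp$. Pairs of fixed points of elements of $\Gamma_*$ are dense in $\partial\HH^n\times\partial\HH^n$. So there is $\gamma\in\Gamma_*$ whose repelling point is not orthogonal to $v$, and whose attracting point $\xi$ lies in $U$ but in no proper subspace spanned by some of the $w_i$. As $l\to\infty$, the line through $\gamma^lv$ converges to $\xi$, and one of the half-spaces bounded by $\gamma^lv^\perp$ shrinks to $\xi$. For large $l$, we can thus set $w_{j+1}:=\gamma^lv$ and replace $U$ by the open disk at infinity of that half-space. After $J$ steps, a long enough segment from $x$ towards $U$ is $J$-rich.

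Let $U_\rho$ be the set of unit tangent vectors to $\Gamma_*\backslash\HH^n$ whose forward segment of length $\rho$ lifts to a $J$-rich segment for $\calW$. These sets are open, increase with $\rho$, and are eventually non-empty. Their union contains every vector whose forward orbit enters one of them, so it has full measure by ergodicity of the geodesic flow. For large $\rho$, there is therefore a continuous function $0\leq\psi_0\leq1$ that vanishes outside $U_\rho$ and has mean greater than $1-\delta$. Lift it to $\Gamma_*\backslash G$. By Lemma \ref{lem:hecke}, there are $g_1,\dots,g_k\in G_K$ such that $\frac1k\sum_a\psi_0(g_a^{-1}y)>1-\delta$ for every $y\in G$, which proves the proposition.
\end{proof}

\section{Systoles}

In this section we prove the following statement. It implies Theorem \ref{thm:sys} upon intersecting $\Gamma_L$ with the fundamental group of $M$.

\begin{prop}\label{prop:subgroup}
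For all large $L$, there is a subgroup $\Gamma_L\subset G_\calO$ of index at most $e^{(n-1+o(1))L}$ whose non-trivial elements move every point of $\HH^n$ by more than $L$.
\end{prop}

Fix $\eps\in(0,1/2)$ and set
\[
h:=n-1,\qquad\eta:=\frac{\eps}{2dm^2},\qquad B:=\lceil100/\eta\rceil,\qquad J:=mB,\qquad\delta:=\frac{\eps}{B+2}.
\]
Let $\rho$ and $g_1,\dots,g_k$ be given by Proposition \ref{prop:colors}, and put $\rho':=\rho+4$. We refer to the indices $a\in\{1,\dots,k\}$ as \emph{colors} and write $\calW_a:=g_a\calW$. After multiplying $v$ by a positive integer, we may assume that every $\calW_a$ is contained in $\calO^m$.

Consider $m$ independent vectors of some $\calW_a$ whose walls meet a common segment of length $\rho$. The entries of their Gram matrix are algebraic integers with all conjugates bounded. The determinant of these vectors therefore takes only finitely many values. Let $D$ be a positive integer divisible in $\calO$ by all of them.

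None of the above depends on $L$. From now on, $L$ is large in terms of these data, and implied constants may depend on them. Set
\[
Q:=\lceil e^{\eta L}\rceil,\qquad r:=\frac{\eta L}{100},\qquad s:=\sqrt L,\qquad\Lambda:=\Lambda(Q,D),\qquad\Lambda':=\Lambda^{-1}\Lambda,
\]
and note that $11hr\leq\eps L$. The group
\[
\Gamma_0:=G_\calO(Q)\cap\bigcap_{a=1}^kg_a\Gamma_*g_a^{-1}
\]
is contained in $\Lambda$ and has index $O(e^{\eps L/2})$ in $G_\calO$. The \emph{label} of a vector in $\calW_a$, or of its wall, is its residue class modulo $Q$. The group $\Gamma_0$ preserves each $\calW_a$ and the labels. By Lemmas \ref{lem:collar} and \ref{lem:displacement}:
\begin{itemize}
\item[(S1)] distinct walls with the same color and label are at least $90r$ apart;
\item[(S2)] non-trivial elements of $\Lambda'^{-1}\Lambda'$ move every point by at least $90r$.
\end{itemize}
In particular, (S2) applies to the subsets $\Gamma_0\subset\Lambda\subset\Lambda'$.

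\subsection{Words}

A \emph{segment} is a unit speed geodesic $\alpha:I\to\HH^n$ defined on a compact interval. Let $\mathbf F_a$ be the free group on the labels of color $a$. We define a word $\omega_a(\alpha)$ by listing in order the labels of the walls of color $a$ that $\alpha$ crosses, with exponent $\pm1$ according to the direction of crossing. If $\alpha$ has length at most $L$, this word has length at most $L+1$. When we count the occurrences of a letter in a word, we include those of its inverse.

\begin{lem}\label{lem:reduced}
If $\alpha$ has length between $90r$ and $L$, then for all but at most $B\delta k$ colors $a$, the word $\omega_a(\alpha)$ is reduced and has a letter read in every time interval of length $2r$ in $I$.
\end{lem}
\begin{proof}
Cut $\alpha$ into at most $B$ pieces of length between $r/2$ and $r$. By Proposition \ref{prop:colors}, for all but at most $B\delta k$ colors, each piece crosses a wall of that color. Consecutive letters are then read at most $2r$ apart, so they have different labels by (S1).
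\end{proof}

Repeated letters are governed by a geometric quantity that does not depend on the color. For $t\in I$, let
\[
E_\alpha(t):=\{g\in\Lambda:\dist(g\alpha(t),\alpha(I))\leq\rho'\}\qquad\text{and}\qquad N_\alpha(t):=\#E_\alpha(t).
\]
We always have $1\in E_\alpha(t)$. For $g\in E_\alpha(t)$, let $\tau(t,g)\in I$ be the time at which $\alpha$ is closest to $g\alpha(t)$. By (S2), $|\tau(t,g)-t|\geq89r$ if $g\neq1$.

\begin{lem}\label{lem:letter}
Let $\alpha$ have length between $\rho$ and $L$, and let $t\in I$. For all but at most $\delta k$ colors $a$, some letter of $\omega_a(\alpha)$ read within $\rho$ of time $t$ occurs at most $N_\alpha(t)$ times, and each of its occurrences is read within $2r$ of $\tau(t,g)$ for some $g\in E_\alpha(t)$.
\end{lem}
\begin{proof}
Let $\sigma$ be a subsegment of length $\rho$ containing $\alpha(t)$, and let $a$ be a color for which $\sigma$ is $J$-rich. Fix $J$ vectors that witness this. Cut $\alpha$ into at most $B$ closed pieces of length at most $r$. Call a piece \emph{heavy} if the labels of at least $m$ of the $J$ vectors are read in it. Since $(m-1)B<J$, one of the $J$ vectors has a label that is read only in heavy pieces. We show that this letter is as required.

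Let $\sigma'$ be a heavy piece. There are independent vectors $w_1,\dots,w_m\in\calW_a$ whose walls meet $\sigma$, and vectors $w_i'\in\calW_a$ with $w_i'\equiv w_i \bmod Q$ whose walls meet $\sigma'$. The numbers $\langle w_i,w_j\rangle-\langle w_i',w_j'\rangle$ lie in $Q\calO$ and have size $O(e^r)=o(Q)$, and their other conjugates are bounded. By \eqref{eq:norm}, they vanish. Hence the linear map $g$ with $gw_i=w_i'$ preserves $f$. If $X$ and $X'$ are the matrices with columns $w_i$ and $w_i'$, then $g-1=(X'-X)X^{-1}$, so $g\in\Lambda$ by the choice of $D$.

Both $g\sigma$ and $\sigma'$ meet the distinct walls $w_1'^\perp$ and $w_2'^\perp$. By Lemma \ref{lem:midpoint}, they come within distance $4$ of each other, so $g\alpha(t)$ is within $\rho'$ of $\sigma'$. Thus $g\in E_\alpha(t)$. Since the projection onto $\alpha(I)$ is $1$-Lipschitz, every time in $\sigma'$ is within $r+\rho'\leq2r$ of $\tau(t,g)$. Finally, by (S1), each $g$ accounts for at most one occurrence of the letter.
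\end{proof}

\subsection{Counting segments}

We next show that there are few segments on which $N_\alpha$ is large. A segment $\alpha:I\to\HH^n$ is \emph{marked} if $0\in I$. Its \emph{grid times} are the elements of $I\cap s\ZZ$. We order them by listing first $0,s,2s,\dots$ and then $-s,-2s,\dots$. A grid time $t$ is \emph{old} if
\[
\dist(\alpha(t),g\alpha(t'))<s
\]
for some $g\in\Lambda'$ and some grid time $t'$ that precedes $t$ in this order. Otherwise it is \emph{new}. Let $F(\alpha)$ be $s$ times the number of new grid times.

\begin{lem}\label{lem:packing}
Every marked segment $\alpha$ of length at most $L$ satisfies
\[
s\sum_{t\text{ new}}N_\alpha(t)\leq L+r.
\]
\end{lem}
\begin{proof}
Consider the pairs $(t,g)$ with $t$ new and $g\in E_\alpha(t)$. If two of them satisfy $|\tau(t,g)-\tau(t',g')|<s-2\rho'$, then $\dist(\alpha(t),g^{-1}g'\alpha(t'))<s$. As both times are new, this forces $t=t'$, and then $g=g'$ by (S2). So there are at most $L/(s-2\rho')+1\leq(L+r)/s$ pairs.
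\end{proof}

The \emph{type} of a segment $\alpha$ is the tuple of words $(\omega_1(\alpha),\dots,\omega_k(\alpha))$. It is invariant under $\Gamma_0$.

\begin{lem}\label{lem:count}
For every $F\geq0$, the marked segments $\alpha$ of length at most $L$ with $F(\alpha)\leq F$ have at most $e^{hF+\eps L}$ different types.
\end{lem}
\begin{proof}
Fix a $G_\calO$-orbit $Z\subset\HH^n$. It is $R$-dense for some constant $R$, and a ball of radius $u$ contains $O(e^{hu})$ of its points.

Cut each of $I\cap[0,\infty)$ and $I\cap(-\infty,0)$ into at most $B$ intervals of length at most $r$. The \emph{checkpoints} are $0$, the largest and smallest grid times, and the first and last old grid times in each interval. There are $O(1)$ checkpoints, and $L^{O(1)}$ possibilities for the set of them. For each checkpoint $t$, choose $z_t\in Z$ within $R$ of $\alpha(t)$. Up to $\Gamma_0$, there are $O(e^{\eps L/2})$ possibilities for $z_0$. We reveal the other points $z_t$ in the order of the grid times. Let $t^-$ be the checkpoint adjacent to $t$ on the side of $0$. There are two kinds of steps.

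Suppose that all grid times strictly between $t^-$ and $t$ are new. Given $z_{t^-}$, there are $O(e^{h|t-t^-|})$ possibilities for $z_t$. The lengths $|t-t^-|$ of these steps add up to at most $F+O(s)$.

Otherwise, $t^-$ and $t$ are the first and last old times of one interval. In particular, $|t-t^-|\leq r$, and there are $t'$ and $g$ as in the definition of an old time. Distinct grid times are at least $s$ apart, so $g\neq1$, and (S2) gives $|t-t'|>r$. Hence $t'$ lies in the interval spanned by the checkpoints already treated. By convexity of the distance function, $t'$ and the points already revealed determine a point $z$ within $R$ of $\alpha(t')$. We have $\dist(gz,z_{t^-})\leq2r$, and by (S2) at most one element $g\in\Lambda'$ has this property. So the choice of $t'$ determines $gz$. Since $\dist(z_t,gz)\leq s+2R$, there are only $e^{O(s)}$ possibilities for $z_t$.

Finally, there are $e^{O(s)}$ possibilities for two points of $Z$ within $R$ of the endpoints of $\alpha$. These determine the type up to $O(1)$ possibilities, because a ball of radius $R$ meets a bounded number of walls. The total is at most $e^{\eps L/2+hF+O(s)}$.
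\end{proof}

\subsection{Random covers}

We need the following estimates on word maps. The argument for (i) is that of \cite{GHSSV}.

\begin{lem}\label{lem:words}
Let $p$ be an odd prime and let $\omega$ be a word of length at most $l$. Replace its letters by independent uniform elements of $\SL_2(\FF_p)$. Then, with absolute implied constants:
\begin{itemize}
\item[(i)] if $\omega$ is non-trivial in the free group, then $\PP[\omega=\pm1]=O(l/p)$;
\item[(ii)] if some letter occurs exactly once, then $\omega$ is uniformly distributed;
\item[(iii)] if some letter occurs exactly twice and $u$ is the subword between its two occurrences, then $\PP[\omega=1\text{ and }u\neq\pm1]=O(l/p^2)$.
\end{itemize}
\end{lem}
\begin{proof}
(i) With probability $1-O(l/p)$, all letters have a non-zero upper left entry. Such a matrix $x$ is parametrized by $(x_{11},x_{12},x_{21})\in\FF_p^\times\times\FF_p^2$, and the entries of $x_{11}x^{\pm1}$ are polynomials of degree at most $2$ in these parameters. So the condition that $\omega$ be scalar is expressed by polynomials of degree at most $2l$. They are not all zero, since otherwise $\omega^2=1$ would hold identically on $\SL_2$ in characteristic $p$, whereas $\SL_2(\FF_p(T))$ contains non-abelian free groups. The Schwartz--Zippel lemma gives the bound.

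(ii) Condition on the other letters.

(iii) Let $x$ be the letter and condition on the others. If the two exponents are opposite, the equation $\omega=1$ confines $x^{\pm1}$ to a coset of the centralizer of $u$, which has at most $2p$ elements when $u\neq\pm1$. Otherwise we may assume that $\omega=u_1xuxu_2$. The equation then reads $y^2=b$, where $y=xu$ is uniform and $b=u_1^{-1}u_2^{-1}u$. By the Cayley--Hamilton theorem, $\mathrm{tr}(y)\,y=b+1$. There are thus at most two solutions if $b\neq-1$, and $O(p^2)$ solutions if $b=-1$. The event $b=-1$ has probability $O(l/p)$ by (i), or probability zero if $b$ is trivial in the free group. As $\#\SL_2(\FF_p)=p^3-p$, the bound follows.
\end{proof}

Let $\kappa:=\lceil(1-\eps)k\rceil$ and use Bertrand's postulate to choose a prime $p$ with
\begin{equation}\label{eq:p}
e^{hL/3+3\eps L}\leq p^\kappa\leq2^\kappa e^{hL/3+3\eps L}.
\end{equation}
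Define homomorphisms $\mathbf F_a\to\SL_2(\FF_p)$ by sending the generators to uniform random elements, independently for all labels and all colors. We say that a segment $\alpha$ \emph{survives} if all $k$ words $\omega_a(\alpha)$ evaluate to $1$. This event depends only on the type of $\alpha$.

\begin{prop}\label{prop:survive}
With probability tending to $1$ as $L\to\infty$, no segment of length between $90r$ and $L$ survives.
\end{prop}
\begin{proof}
We first discard a bad event. Let $\calE$ be the event that there are a marked segment $\beta$ of length at most $L$ and a set $S$ of colors with
\[
p^{\#S}>e^{hF(\beta)+2\eps L}
\]
such that, for each $a\in S$, some non-empty reduced subword of $\omega_a(\beta)$ evaluates to $\pm1$. There are $L^{O(1)}$ choices for $F(\beta)$, for $S$ and for the positions of the subwords. By Lemmas \ref{lem:count} and \ref{lem:words}(i), we get $\PP[\calE]\leq L^{O(1)}e^{-\eps L}\to0$.

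We now divide the segments $\alpha$ of length between $90r$ and $L$ into cases according to $\mu:=\min_tN_\alpha(t)$. In each case we take a union bound over types, fixing one segment of each type. For each segment, we apply Lemma \ref{lem:reduced} once and Lemma \ref{lem:letter} at most twice. This excludes at most $(B+2)\delta k=\eps k$ colors. We select $\kappa$ of the remaining colors and call them \emph{usable}.

\smallskip
\noindent\emph{Case 1: $\mu=1$.} In each usable color, some letter occurs exactly once by Lemma \ref{lem:letter}. So $\alpha$ survives with probability $O(p^{-3\kappa})$. By Lemmas \ref{lem:packing} and \ref{lem:count}, there are at most $e^{h(L+r)+\eps L}$ types. The product tends to zero by \eqref{eq:p}.

\smallskip
\noindent\emph{Case 2: $\mu\geq3$.} By Lemmas \ref{lem:reduced} and \ref{lem:words}(i), $\alpha$ survives with probability at most $L^{O(1)}p^{-\kappa}$. For any marking, Lemma \ref{lem:packing} gives $F(\alpha)\leq(L+r)/3$, so there are at most $e^{h(L+r)/3+\eps L}$ types. The product again tends to zero.

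\smallskip
\noindent\emph{Case 3: $\mu=2$.} A time $t$ with $E_\alpha(t)=\{1,g\}$ has a \emph{partner} $\tau(t,g)$. Choose such a time $t_0$, with partner $\tau_0$, so that $\lambda:=|t_0-\tau_0|$ is within $1$ of its infimum. Recall that $\lambda\geq89r$. Let $\beta$ be the restriction of $\alpha$ to the times within $2r$ of the interval between $t_0$ and $\tau_0$. The \emph{core} is the set of times between $t_0$ and $\tau_0$ at distance at least $5r$ from both.

For each usable color $a$, apply Lemma \ref{lem:letter} to $\alpha$ at $t_0$. It provides a letter that occurs once or twice in $\omega_a(\alpha)$. If it occurs twice, we call the color \emph{double} and let $u_a$ be the subword between the two occurrences. These are read within $2r$ of $t_0$ and $\tau_0$ respectively. So $u_a$ is a subword of $\omega_a(\beta)$ and contains every letter read within $\rho$ of the core. It is non-empty and reduced by Lemma \ref{lem:reduced}.

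\smallskip
\noindent\emph{Case 3a: $N_\beta(t_1)=1$ for some $t_1$ in the core.} By Lemma \ref{lem:letter} applied to $\beta$ at $t_1$, each $u_a$ has a letter that occurs in it exactly once, so $\PP[u_a=\pm1]=O(p^{-3})$. By Lemma \ref{lem:words}, it follows that $\PP[\omega_a(\alpha)=1]=O(L/p^2)$ for every usable color. So $\alpha$ survives with probability at most $L^{O(1)}p^{-2\kappa}$. Since $F(\alpha)\leq(L+r)/2$, there are at most $e^{h(L+r)/2+\eps L}$ types, and the product tends to zero.

\smallskip
\noindent\emph{Case 3b: $N_\beta\geq2$ on the core.} We claim that $N_\alpha\geq3$ on the core. Indeed, if $t$ is in the core and $1\neq g\in E_\beta(t)$, then $g\in E_\alpha(t)$, and $\tau(t,g)$ is within $\rho'$ of the domain of $\beta$. Hence $|t-\tau(t,g)|\leq\lambda-3r+\rho'<\lambda-1$. By the choice of $t_0$, this rules out $N_\alpha(t)=2$.

Translate the parameter so that the domain of $\beta$ starts at $0$. The new times of $\beta$ are then exactly the new times of $\alpha$ in that domain, so $F(\beta)\leq F(\alpha)$. At most $15r/s$ of them lie outside the core. Lemma \ref{lem:packing} therefore gives $2F(\alpha)+F(\beta)\leq L+16r$, and hence
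\begin{equation}\label{eq:FF}
F(\alpha)+F(\beta)\leq\tfrac23\bigl(2F(\alpha)+F(\beta)\bigr)\leq\tfrac23L+11r.
\end{equation}

Let $S$ be the random set of double colors $a$ for which $u_a$ evaluates to $\pm1$. By Lemma \ref{lem:words} and the independence of the colors, the probability that $\alpha$ survives and that $S$ equals a given set $S_0$ is at most
\[
L^{O(1)}\,p^{-\#S_0}\,p^{-2(\kappa-\#S_0)}=L^{O(1)}\,p^{\#S_0-2\kappa}.
\]
Outside $\calE$, we have $p^{\#S}\leq e^{hF(\beta)+2\eps L}$. We now sum over the possible sets $S_0$, over the $L^{O(1)}$ values of the pair $(F(\alpha),F(\beta))$, and over the at most $e^{hF(\alpha)+\eps L}$ corresponding types. By \eqref{eq:FF} and \eqref{eq:p}, the probability that $\calE$ does not occur and some segment in this case survives is at most
\[
L^{O(1)}\,e^{2hL/3+11hr+3\eps L}\,p^{-2\kappa}\leq L^{O(1)}e^{-2\eps L},
\]
which tends to zero.
\end{proof}

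\begin{proof}[Proof of Proposition \ref{prop:subgroup}]
The walls of color $a$ are disjoint and locally finite, so their dual graph is a tree. Hence $\omega_a([x,y])\,\omega_a([y,z])=\omega_a([x,z])$ in $\mathbf F_a$ for all points $x,y,z$ off these walls. If $o$ lies on no wall, it follows that $\gamma\mapsto\omega_a([o,\gamma o])$ is a homomorphism $\Gamma_0\to\mathbf F_a$. Fix an outcome as in Proposition \ref{prop:survive}, and let $\Gamma_L$ be the kernel of the composition
\[
\Gamma_0\longrightarrow\mathbf F_1\times\dots\times\mathbf F_k\longrightarrow\SL_2(\FF_p)^k.
\]

Let $\gamma\in\Gamma_L$ be non-trivial. By (S2), it is loxodromic with translation length at least $90r$. Choose a point $x$ on its axis that lies on no wall except those containing the axis, and let $\alpha=[x,\gamma x]$. If the axis lies in a wall of color $a$, then $\omega_a(\alpha)$ is empty. Otherwise, $\omega_a(\alpha)$ is conjugate to the image of $\gamma$ in $\mathbf F_a$. So $\alpha$ survives, and its length must exceed $L$.

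By \eqref{eq:p}, we have
\[
\log[G_\calO:\Gamma_L]\leq\frac{\eps L}2+3k\log p+O(1)\leq\left(\frac\eps2+\frac{h+9\eps}{1-\eps}\right)L+O(1).
\]
Since $\eps$ can be taken arbitrarily small, the proposition follows.
\end{proof}

\section{Kissing numbers}

We now prove Theorem \ref{thm:kiss}. From the previous section we keep only Proposition \ref{prop:subgroup}, and constants now depend only on $n\geq5$. Let $\varphi=(1+\sqrt5)/2$ and take
\[
K=\QQ(\sqrt5),\qquad\calO=\ZZ[\varphi],\qquad f=-\varphi x_0^2+x_1^2+\dots+x_n^2.
\]
We write $\bar x$ for the Galois conjugate of $x\in K$, and set $\mathbf e:=(0,\dots,0,1)$. Let $\Gamma_1$ be the group of matrices in $\GL_m(\calO)$ that preserve $f$ and the sheet $\HH^n$. It contains $G_\calO$ with index $2$.

The multiples of $\bar\varphi$ are equidistributed modulo $1$. Consequently, for any bounded interval $U$ of positive length $|U|$,
\begin{equation}\label{eq:weyl}
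\#\{x\in\calO:T\leq x\leq2T,\ \bar x\in U\}\sim|U|\,T/\sqrt5\qquad\text{as }T\to\infty.
\end{equation}
In particular, there are arbitrarily large $q\in1+2\calO$ with $1.12\leq\bar q\leq1.18$. For each large $q$ of this kind, we will construct a manifold with systole
\[
L:=2\arccosh(q^4-1)=8\log q+O(1).
\]

\subsection{The manifolds}

\begin{lem}\label{lem:gap}
Let $\nu\in\{q,q^2\}$. If $w,w'\in\calO^m$ are distinct, congruent modulo $\nu$, and satisfy $f(w)=f(w')=1$, then $\cosh\dist(w^\perp,w'^\perp)\geq\nu^2-1$.
\end{lem}
\begin{proof}
The number $2-2\langle w,w'\rangle=f(w-w')$ is non-zero and divisible by $\nu^2$. As $\nu$ is coprime to $2$, we get $\langle w,w'\rangle=1-\nu^2z$ with $0\neq z\in\calO$. The conjugate form is positive definite, so $0<\bar z\leq2/\bar\nu^2<1.6<\varphi$. If $|z|<1$, then the non-zero integer $z\bar z$ equals $\pm1$, and $\bar z$ is a unit in the interval $(1,\varphi)$. There is no such unit, so $|z|\geq1$ and $|\langle w,w'\rangle|\geq\nu^2-1$.
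\end{proof}

Let
\[
\calV:=\{w\in\calO^m:f(w)=1,\ w\equiv\mathbf e\bmod q\},
\]
and call the hyperplanes $w^\perp$ with $w\in\calV$ \emph{mirrors}. By Lemma \ref{lem:gap}, distinct vectors of $\calV$ have mirrors at distance at least $b:=\arccosh(q^2-1)$. Since $\cosh2b=2(q^2-1)^2-1>q^4-1$, we have
\begin{equation}\label{eq:four}
L<4b.
\end{equation}

Let $\Gamma_q$ be the group of $\gamma\in\Gamma_1$ such that $\gamma\mathbf e\equiv\chi(\gamma)\mathbf e\bmod q$ for some sign $\chi(\gamma)=\pm1$. It acts on $\calV$ by $w\mapsto\chi(\gamma)\gamma w$. Its index in $\Gamma_1$ is at most the number of solutions of $f(x)=1$ in $(\calO/q)^m$. Modulo a prime ideal of odd norm $P$, the form $f$ is non-degenerate, so this equation has at most $P^n(1+P^{-n/2})$ solutions. By Hensel's lemma, the Chinese remainder theorem and the convergence of $\prod(1+P^{-n/2})$, we obtain
\begin{equation}\label{eq:index}
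[\Gamma_1:\Gamma_q]=O(q^n).
\end{equation}

For $w\in\calV$, the reflection $R_w(x)=x-2\langle x,w\rangle w$ belongs to $\Gamma_q$. These reflections generate a normal subgroup $W$ of $\Gamma_q$. The mirrors cut $\HH^n$ into closed convex \emph{chambers}, whose dual graph is a tree. Fix a chamber $C$ and let $H$ be its stabilizer in $\Gamma_q$. We use the following standard facts about groups generated by reflections in disjoint mirrors (see \cite{Vinberg}). The group $W$ acts simply transitively on the chambers, and is the free product of the groups $\{1,R_w\}$ over the mirrors bounding $C$. Thus $\Gamma_q=W\rtimes H$. If $\pi:\Gamma_q\to H$ is the projection, then the folding map $\HH^n\to W\backslash\HH^n=C$ is $1$-Lipschitz and $\pi$-equivariant.

Consider the finite affine space
\[
\Omega:=\{x\in(\calO/q^2)^m:x\equiv\mathbf e\bmod q,\ x_n=1\},
\]
which has $(q\bar q)^n=O(q^n)$ points. For $x\equiv\mathbf e\bmod q$, the condition $x_n=1$ is equivalent to $f(x)=1$ in $\calO/q^2$. So $\Omega$ contains the reductions of the vectors in $\calV$, and is preserved by $x\mapsto\chi(\gamma)\gamma x$ for $\gamma\in\Gamma_q$. Define
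\[
\gamma\ast x:=\chi(\gamma)\gamma x\quad\text{for }\gamma\in H,\qquad\qquad R_w\ast x:=2w-x\quad\text{if }w\in\calV\text{ and }w^\perp\text{ bounds }C.
\]
The maps $x\mapsto2w-x$ are involutions, so they define an action of the free product $W$. The two rules respect the relations $\gamma R_w\gamma^{-1}=R_{\chi(\gamma)\gamma w}$ for $\gamma\in H$. They therefore define an action $\ast$ of $\Gamma_q$ on $\Omega$. If $w^\perp$ and $w'^\perp$ both bound $C$, then
\begin{equation}\label{eq:translation}
(R_wR_{w'})\ast x=x+2(w-w').
\end{equation}

With $\Gamma_L$ as in Proposition \ref{prop:subgroup}, let
\[
\Gamma:=\{\gamma\in\Gamma_q:\det\gamma=1,\ \gamma\ast\mathbf e=\mathbf e,\ \pi(\gamma)\in\Gamma_L\}\qquad\text{and}\qquad M:=\Gamma\backslash\HH^n.
\]
We have $[\Gamma_q:\Gamma]\leq2\cdot\#\Omega\cdot[\Gamma_1:\Gamma_L]$. Together with \eqref{eq:index}, this gives
\begin{equation}\label{eq:volume}
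\vol(M)\leq q^{2n+8(n-1)+o(1)}=q^{10n-8+o(1)}.
\end{equation}

\begin{prop}\label{prop:manifold}
The group $\Gamma$ is torsion-free and $\sys(M)\geq L$. Moreover, if $w,w'\in\calV$ are congruent modulo $q^2$ and their mirrors are at distance $L/2$, then all conjugates of $R_wR_{w'}$ in $\Gamma_q$ belong to $\Gamma$, and they have translation length $L$.
\end{prop}
\begin{proof}
Suppose that a non-trivial $\gamma\in\Gamma$ moves some point by at most $L$. By folding, so does $\pi(\gamma)\in\Gamma_L$. Hence $\pi(\gamma)=1$, that is, $\gamma\in W$. As $\det\gamma=1$, it is conjugate in $W$ to a cyclically reduced product of an even number $j\geq2$ of generators. It acts on the dual tree with translation length $j$, so a generic point $x$ is separated from $\gamma^ix$ by at least $ij$ mirrors. Letting $i\to\infty$, we see that the translation length of $\gamma$ in $\HH^n$ is at least $jb$. By \eqref{eq:four}, we must have $j=2$.

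So $\gamma$ is conjugate in $W$ to $R_wR_{w'}$ for two distinct mirrors bounding $C$. Since $\gamma$ fixes a point of $\Omega$, equation \eqref{eq:translation} gives $w\equiv w'\bmod q^2$. The element $\gamma$ is loxodromic with translation length $2\dist(w^\perp,w'^\perp)$, which is at least $L$ by Lemma \ref{lem:gap}. This proves the first assertion.

Now let $w,w'$ be as in the second assertion. Since $L/2<2b$, no other mirror meets the common perpendicular between their mirrors, which therefore bound a common chamber. The action of $\Gamma_q$ on $\calV$ preserves congruence modulo $q^2$, so after conjugating we may assume that this chamber is $C$. Then $R_wR_{w'}$ acts trivially on $\Omega$ by \eqref{eq:translation}, has determinant $1$, and lies in the kernel of $\pi$. These three properties are invariant under conjugation in $\Gamma_q$.
\end{proof}

\subsection{The shortest geodesics}

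It remains to find many pairs of mirrors as in Proposition \ref{prop:manifold}. We use G\"otzky's theorem \cite{Gotzky}. It states that the number of representations of a totally positive $\nu\in\ZZ[\varphi]$ as an ordered sum of four squares is
\[
8\sum_{\mathfrak a\mid\nu}\mathrm N(\mathfrak a)-4\sum_{2\mid\mathfrak a\mid\nu}\mathrm N(\mathfrak a)+8\sum_{4\mid\mathfrak a\mid\nu}\mathrm N(\mathfrak a),
\]
where $\mathfrak a$ ranges over ideals and $\mathrm N$ is the norm. We only need that this number is at least $\nu\bar\nu$.

\begin{lem}\label{lem:vectors}
Let $Y$ be the set of $y\in\calO^m$ with $y_n=0$, $q^2\leq y_0\leq2q^2$ and $f(y)=2-q^4$. There is a constant $c>0$ such that $\#Y\geq cq^{2n-4}$ for all large $q$.
\end{lem}
\begin{proof}
Let $\theta:=1/(10n)$. Choose $y_0\in[q^2,2q^2]$ and $y_5,\dots,y_{n-1}\in[\theta q^2/2,\theta q^2]$ in $\calO$, all with conjugates in $[-\theta,\theta]$. By \eqref{eq:weyl}, the number of choices for these $n-4$ coordinates is at least a constant times $q^{2(n-4)}$. We must then solve
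\[
y_1^2+y_2^2+y_3^2+y_4^2=\nu:=2-q^4+\varphi y_0^2-\sum_{i=5}^{n-1}y_i^2.
\]
Here $\nu\geq(\varphi-1-n\theta^2)q^4\geq q^4/2$ and $\bar\nu\geq2-1.18^4-n\theta^2\geq1/20$. So there are at least $q^4/40$ solutions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kiss}]
For $y\in Y$, let $w_y:=q^2y+(1-q^4)\mathbf e$. Then
\[
f(w_y)=1,\qquad w_y\equiv\mathbf e\bmod q^2,\qquad\langle w_y,\mathbf e\rangle=1-q^4.
\]
So Proposition \ref{prop:manifold} applies to the pairwise distinct elements $\gamma_y:=R_{\mathbf e}R_{w_y}$. In particular, $\sys(M)=L$. The axis of $\gamma_y$ is the intersection of $\HH^n$ with the span of $\mathbf e$ and $y$. It contains the point $y/\sqrt{q^4-2}$, which is within distance $2$ of $o:=(\varphi^{-1/2},0,\dots,0)$ because $y_0\leq2q^2$.

To each pair $(\Gamma g,y)\in(\Gamma\backslash\Gamma_q)\times Y$, associate the conjugacy class of $g\gamma_yg^{-1}$ in $\Gamma$. This class corresponds to an oriented closed geodesic of length $L$ in $M$. We claim that each class comes from $O(L)$ pairs. Fix an element $\gamma$ of the class and a segment of length $L$ on its axis. For any pair that gives this class, we can choose the representative $g$ so that $g\gamma_yg^{-1}=\gamma$. After multiplying $g$ by a power of $\gamma$, we can also arrange that $go$ is within distance $2$ of the segment. The fixed lattice $\Gamma_1$ has only $O(L)$ elements $g$ with the latter property, and $g$ determines $y$. This proves the claim.

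By \eqref{eq:index}, we have $\vol(M)=O(q^n[\Gamma_q:\Gamma])$. With Lemma \ref{lem:vectors}, we conclude that
\[
\kiss(M)\geq c'\,\frac{[\Gamma_q:\Gamma]\,q^{2n-4}}L\geq c''\vol(M)\,\frac{q^{n-4}}L
\]
for some constants $c',c''>0$. Since $\sys(M)=L=8\log q+O(1)$, this is the first inequality in the theorem. By \eqref{eq:volume}, we also have $q^{n-4}/L\geq\vol(M)^{\frac{n-4}{10n-8}-o(1)}$ as $q\to\infty$, which gives the second.
\end{proof}

\begin{thebibliography}{GHSSV09}

\bibitem[Ago06]{Agol} I.~Agol, \emph{Systoles of hyperbolic 4-manifolds}, arXiv:math/0612290.

\bibitem[BS94]{BS} P.~Buser and P.~Sarnak, \emph{On the period matrix of a Riemann surface of large genus}, Invent. Math. \textbf{117} (1994), 27--56.

\bibitem[BT11]{BT} M.~Belolipetsky and S.~Thomson, \emph{Systoles of hyperbolic manifolds}, Algebr. Geom. Topol. \textbf{11} (2011), 1455--1469.

\bibitem[Cai26]{Cai} Y.~Cai, \emph{A note on surfaces with large systoles}, arXiv:2608.26660.

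\bibitem[COU01]{COU} L.~Clozel, H.~Oh and E.~Ullmo, \emph{Hecke operators and equidistribution of Hecke points}, Invent. Math. \textbf{144} (2001), 327--351.

\bibitem[DFM24]{DFM} C.~D\'oria, E.~M.~S. Freire and P.~G.~P. Murillo, \emph{Hyperbolic manifolds with a large number of systoles}, Trans. Amer. Math. Soc. \textbf{377} (2024), arXiv:2210.00154.

\bibitem[ES63]{ES} P.~Erd\H{o}s and H.~Sachs, \emph{Regul\"are Graphen gegebener Taillenweite mit minimaler Knotenzahl}, Wiss. Z. Martin-Luther-Univ. Halle-Wittenberg Math.-Natur. Reihe \textbf{12} (1963), 251--257.

\bibitem[FBP22]{FBP} M.~Fortier Bourque and B.~Petri, \emph{Kissing numbers of closed hyperbolic manifolds}, Amer. J. Math. \textbf{144} (2022), 1067--1085.

\bibitem[GHSSV09]{GHSSV} A.~Gamburd, S.~Hoory, M.~Shahshahani, A.~Shalev and B.~Vir\'ag, \emph{On the girth of random Cayley graphs}, Random Structures Algorithms \textbf{35} (2009), 100--117.

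\bibitem[G\"ot28]{Gotzky} F.~G\"otzky, \emph{\"Uber eine zahlentheoretische Anwendung von Modulfunktionen zweier Ver\"anderlicher}, Math. Ann. \textbf{100} (1928), 411--437.

\bibitem[KSV07]{KSV} M.~G. Katz, M.~Schaps and U.~Vishne, \emph{Logarithmic growth of systole of arithmetic Riemann surfaces along congruence subgroups}, J. Differential Geom. \textbf{76} (2007), 399--422.

\bibitem[LP23]{LP} M.~Liu and B.~Petri, \emph{Random surfaces with large systoles}, arXiv:2312.11428.

\bibitem[Lub96]{Lubotzky} A.~Lubotzky, \emph{Free quotients and the first Betti number of some hyperbolic manifolds}, Transform. Groups \textbf{1} (1996), 71--82.

\bibitem[Mil76]{Millson} J.~J. Millson, \emph{On the first Betti number of a constant negatively curved manifold}, Ann. of Math. \textbf{104} (1976), 235--247.

\bibitem[Mor15]{Morris} D.~W. Morris, \emph{Introduction to arithmetic groups}, Deductive Press, 2015.

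\bibitem[Mur19]{Murillo} P.~G.~P. Murillo, \emph{Systole of congruence coverings of arithmetic hyperbolic manifolds}, with an appendix by C.~D\'oria and P.~G.~P. Murillo, Groups Geom. Dyn. \textbf{13} (2019), 1083--1102.

\bibitem[Mur26]{MurilloSurvey} P.~G.~P. Murillo, \emph{On systole, kissing number, and volume of arithmetic manifolds}, Commun. Math. \textbf{34} (2026), no.~2, Paper no.~13.

\bibitem[Par13]{Par} H.~Parlier, \emph{Kissing numbers for surfaces}, J. Topol. \textbf{6} (2013), 777--791.

\bibitem[Pet20]{PetriNotes} B.~Petri, \emph{Extremal problems and probabilistic methods in hyperbolic geometry}, lecture notes, 2020.

\bibitem[PW18]{PW} B.~Petri and A.~Walker, \emph{Graphs of large girth and surfaces of large systole}, Math. Res. Lett. \textbf{25} (2018), 1937--1956.

\bibitem[Sch97]{Schmutz} P.~Schmutz Schaller, \emph{Extremal Riemann surfaces with a large number of systoles}, Contemp. Math. \textbf{201} (1997), 9--19.

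\bibitem[Vin85]{Vinberg} E.~B. Vinberg, \emph{Hyperbolic reflection groups}, Russian Math. Surveys \textbf{40} (1985), 31--75.

\end{thebibliography}

\end{document}
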